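# Conformal nets are generated by Wightman fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every conformally covariant Haag–Kastler net in spacetime dimension $d\ge3$ is generated by Wightman fields satisfying polynomial energy bounds. We assume no stress-energy tensor, no phase-space condition and no discreteness of the spectrum. In $d=2$ we prove the same for every diffeomorphism covariant net whose conformal Hamiltonian has discrete spectrum, rational or not. The key step for $d\ge3$ is a universal bound on the vacuum relative entropy of a double cone in terms of the conformal energy.

## 1. Introduction

A quantum field theory can be described by Wightman fields or by a net of local von Neumann algebras. It is a long-standing problem whether a net determines pointlike fields that generate it. The best results known to me are the following.

* **General nets.** Fredenhagen and Hertel [FrH] defined the energy-bounded field content of a net, which a priori may be trivial. Bostelmann [Bo] determined it under an additional phase-space hypothesis.
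* **Chiral nets on the circle.** Fredenhagen and Jörß [FJ, Jö] constructed pointlike fields and correlation functions. Henriques and Tener [HT1–HT3] proved that every diffeomorphism covariant chiral net comes from an energy-bounded, strongly local vertex operator algebra, as conjectured in [CKLW]. Their proof uses holomorphy and the semigroup of annuli.
* **Full two-dimensional theories.** Adamo, Giorgetti and Tanimoto [AGT1, AGT2] constructed Wightman fields for pointed and lattice extensions, starting from given chiral charged fields with energy bounds. The non-pointed case is raised in [AGT1, §7].

I know of no general existence theorem for conformal nets in any dimension $d\ge2$. This paper proves one.

### Setting

Let $G$ be the universal cover of $SO_0(d,2)$. Its Lie algebra $\mathfrak g$ consists of conformal vector fields on Minkowski space $\mathbb R^d\ni(t,\mathbf x)$. Put
$$P=\partial_t,\quad D=t\partial_t+\mathbf x\cdot\nabla,\quad K=(t^2+|\mathbf x|^2)\partial_t+2t\,\mathbf x\cdot\nabla,$$
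$$H=\tfrac12(P+K),\qquad B=\tfrac12(P-K).$$
Let $O_\ell=\{|t|+|\mathbf x|<\ell\}$. In a unitary representation $U$ we denote an element of $\mathfrak g$ and its generator by the same letter, so that $U(\exp sX)=e^{isX}$.

A **conformal net** assigns von Neumann algebras $\mathcal A(O)$ on a Hilbert space $\mathcal H$ to the double cones $O$, subject to the following axioms.

* **(N1)** Isotony and locality hold.
* **(N2)** There is a strongly continuous unitary representation $U$ of $G$ such that $\alpha_g=\operatorname{Ad}U(g)$ maps $\mathcal A(O)$ onto $\mathcal A(gO)$ whenever $g$ is joined to the identity by a path along which $\overline O$ stays in $\mathbb R^d$.
* **(N3)** $P\ge0$. There is a $U$-invariant unit vector $\Omega$, unique up to a phase, and it is cyclic for every $\mathcal A(O)$.
* **(N4)** The modular operator of $M:=\mathcal A(O_1)$ and $\Omega$ is $\Delta=e^{-2\pi B}$.

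In the usual frameworks (N4) is automatic. See [BGL, Theorem 2.3] for additive nets in $d\ge3$, and [KL, §2] for nets on the two-dimensional Einstein cylinder.

Let $\Pi_E$ be the spectral projection of $H$ for $[0,E]$, and put
$$\mathcal H_E=\Pi_E\mathcal H,\qquad V=\bigcup_E\mathcal H_E,\qquad \mathcal D=\bigcap_n\operatorname{Dom}H^n .$$
For $y\in M$ put $j(y)=\Delta^{1/4}y\Omega$. Let $\delta_\rho$ be the adjoint action of the dilation by $\rho$.

### Results

**Theorem A.** *Let $\mathcal A$ be a conformal net on $\mathbb R^d$. Assume either that $d\ge3$, or that $d=2$, $\mathcal A$ is diffeomorphism covariant and $\dim\mathcal H_E<\infty$ for all $E$. Then there is an injective linear map $v\mapsto\Phi_v$ from $V$ to the tempered operator-valued distributions on the invariant domain $\mathcal D$ with the following properties.*

1. *(Wightman axioms.) The family is closed under adjoints, each $\Phi_v$ lies in a finite-component Poincaré multiplet, the fields commute at spacelike separation, and $\Omega$ is cyclic.*
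2. *(Energy bounds.) There are a constant $b_0$ and Schwartz seminorms $p_E$ such that*
$$\|\Phi_v(f)\xi\|\le p_E(f)\,\|v\|\,\|(1+H)^{b_0(1+E)}\xi\|\qquad(v\in\mathcal H_E,\ \xi\in\mathcal D).$$
*For $d\ge3$, $b_0$ and $p_E$ do not depend on the net.*
3. *(Generation.) $\mathcal A(O)$ is the von Neumann algebra generated by the closures of the $\Phi_v(f)$ with $f\in C_c^\infty(O)$. In particular, fields smeared in spacelike separated double cones commute strongly.*
4. *(State–field correspondence.) The fields are $G$-covariant, and $\delta_\rho(\Phi_v(x))=\Phi_{\rho^Hv}(\rho x)$. A lowest weight vector with $Hv=hv$ gives a $G$-primary field of dimension $h$. If $H$ has pure point spectrum, these primary fields suffice in 3.*
5. *(Completeness.) For $y\in M$ and $\Lambda,E,\varepsilon>0$, as $\rho\to0$,*
$$\big\|\Pi_\Lambda\big(\delta_\rho(y)-\Phi_{\rho^H\Pi_Ej(y)}(0)\big)\Pi_\Lambda\big\|=O(\rho^{E-\varepsilon}).$$

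For a unit vector $\psi$, let $S_O(\psi)$ be the relative entropy [Ar] of the state of $\psi$ with respect to the vacuum on $\mathcal A(O)$.

**Theorem B.** *For each $d\ge3$ there is a constant $C_d$ such that, in every conformal net on $\mathbb R^d$ and for every unit vector $\psi\in\operatorname{Dom}H^{1/2}$,*
$$S_{O_1}(\psi)\le C_d\,\langle\psi,H\psi\rangle .$$

Upper bounds of this Bekenstein type were known for localized and approximately localized states [Lo, HL]. Theorem B needs no localization.

In $d=2$, Theorem A covers the full loop group models at all levels and the full $c<1$ Virasoro models named in [AGT1, §7], as well as all irrational theories with discrete spectrum. We prove covariance of the fields under $G$ only. We make no claim about essential self-adjointness, or about the converse passage from fields to nets.

### Method

Ceyhan and Faulkner [CF], proving a conjecture of Wall [Wa], related the shape derivative of relative entropy to the energy of a Connes cocycle flow. We use the flow to extract energy from a small double cone. The amounts extracted from spacelike separated cones add, and their sum cannot exceed the total energy. For $d\ge3$ the resulting bound on the entropy derivative is integrable, which gives Theorem B.

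The entropy bound yields a quantitative Reeh–Schlieder theorem. An iteration modelled on Nelson's hypercontractivity [Ne] then approximates each $v\in V$ with exponentially small error by local operators of polynomial size. These operators converge to $\Phi_v(0)$.

## 2. Preliminaries

Constants $C,c>0$ may change from line to line. For $d\ge3$ they never depend on the net. Fix a norm on $\mathfrak g$. We use three standard facts about positive energy representations.

**(R1)** $H$ is an interior point of the convex cone generated by the adjoint orbit of $P$. Hence $\mathfrak g$ has a basis of positive generators, and $\pm X\le C\|X\|H$. In particular $\ker H=\mathbb C\Omega$.

**(R2)** $\operatorname{ad}H$ has eigenvalues $0,\pm1$ on $\mathfrak g_{\mathbb C}$. Hence $X\mathcal H_E\subset\mathcal H_{E+1}$ and $\|X\xi\|\le C\|X\|\|(1+H)\xi\|$, and $\mathcal D$ is the space of smooth vectors. Let $\mathcal H^k$, $k\in\mathbb R$, be the completion of $\mathcal D$ in the norm $\|(1+H)^k\cdot\|$. Then $X:\mathcal H^{k+1}\to\mathcal H^k$ is bounded. The representation $U$ is strongly continuous on $\mathcal H^k$, with norms polynomially bounded in $\|\operatorname{Ad}g^{\pm1}\|$.

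In particular $\langle X\rangle_\chi=\langle\chi,X\chi\rangle$ is defined for $\chi\in\mathcal H^{1/2}$, and
$$\langle\chi,e^{itX}\chi\rangle=\|\chi\|^2+it\langle X\rangle_\chi+o(t).\tag{2.1}$$

**(R3)** $O_1$ is conformally equivalent to the forward light cone, with $B$ corresponding to dilations. This gives a grading $\mathfrak g=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak g_+$ with
$$\Delta^{is}X\Delta^{-is}=e^{-2\pi s}X_-+X_0+e^{2\pi s}X_+ .\tag{2.2}$$
The flows of $\mathfrak g_0$ preserve $O_1$. The elements $P_\pm:=H\pm D\in\mathfrak g_\pm$ are time translates of $K/2$. Their orbits $\mathcal C_\pm$ under the flows of $\mathfrak g_0$ are open in $\mathfrak g_\pm$. Every $X\in\mathcal C_\pm$ is positive and satisfies $e^{\mp itX}Me^{\pm itX}\subset M$ for $t\ge0$.

The operator $2H$ is essentially self-adjoint on $\mathcal D$, so it is the form sum of $P_+$ and $P_-$. A vector with finite $\langle P_+\rangle$ and $\langle P_-\rangle$ therefore lies in $\mathcal H^{1/2}$.

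Call a bounded operator $z$ *smooth* if $g\mapsto\alpha_g(z)$ is norm-smooth. Smooth operators form a $*$-algebra and preserve $\mathcal D$. For each double cone $O$,
$$\{z\Omega:\ z\in\mathcal A(O)'\text{ smooth}\}\ \text{ is dense in every }\mathcal H^k.\tag{2.3}$$
To see this, smear operators from a distant double cone with an approximate identity $f\in C_c^\infty(G)$, and use (N3) and the boundedness of $U(f):\mathcal H\to\mathcal H^k$.

We identify $\mathcal H$ with Haagerup's $L^2(M)$, and normal states with their densities [Te]. Thus $\Omega=\omega^{1/2}$, where $\omega$ is the vacuum state, and $j(y)=\omega^{1/4}y\,\omega^{1/4}$. We have $\|j(y)\|\le\|y\|$ and $j(y^*)=Jj(y)$, where $J$ is the modular conjugation.

The next identity is due to Buchholz, D'Antoni and Longo [BDL].

**Lemma 2.1.** *For $y\in M$ and $0<\rho\le1$ we have $j(\delta_\rho y)=\rho^Hj(y)$. Consequently $J$ commutes with $H$.*

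*Proof.* Let $t\ge0$. The two sides of
$$\Delta^\zeta e^{\mp itP_\pm}y\Omega=\exp(\mp it\,e^{\mp2\pi i\zeta}P_\pm)\,\Delta^\zeta y\Omega$$
are continuous on $0\le\operatorname{Re}\zeta\le\frac12$ and analytic inside. They agree on the imaginary axis by (2.2), hence everywhere. At $\zeta=\frac14$ we get
$$j(e^{\mp itP_\pm}ye^{\pm itP_\pm})=e^{-tP_\pm}j(y).$$
Now apply the Trotter formula to $D=\frac12(P_+-P_-)$ and $H=\frac12(P_++P_-)$. ∎

## 3. Conformal charges under the cocycle flow

Fix a unit vector $\psi$. A family of contractions $w_t$ *has slope* $\lambda\in\mathbb R$ if $\langle\psi,w_t\psi\rangle=1+i\lambda t+o(t)$.

**Lemma 3.1.**

*(i) Slopes add under products and change sign under adjoints.*

*(ii) Let $Z$ be a real random variable whose positive or negative part is integrable. Its characteristic function is $1+i\lambda t+o(t)$ if and only if $Z$ is integrable with mean $\lambda$.*

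*Proof.* (i) If $w_t$ has a slope, then $\|(w_t-1)\psi\|^2$ and $\|(w_t^*-1)\psi\|^2$ are at most $2-2\operatorname{Re}\langle\psi,w_t\psi\rangle=o(t)$. So for two such families $\langle\psi,(w_t-1)(w_t'-1)\psi\rangle=o(t)$.

(ii) The "if" part is elementary. Conversely, the expansion implies that sample means of $Z$ converge to $\lambda$ in distribution. By the strong law they converge almost surely to $\mathbb EZ\in[-\infty,\infty]$. ∎

Let $\varphi$ be the state of $\psi$ on $M$. Let $\hat\psi=\varphi^{1/2}$ be its representative in the natural cone. Let $u_s=\omega^{is}\varphi^{-is}\in M$ be the Connes cocycle, and $u'_s\in M'$ the corresponding cocycle for $M'$. These are partial isometries, and
$$u_s^*u_s\psi=\psi,\qquad u_s\psi=\Delta^{is}u_s'\psi\tag{3.1}$$
(see [CF, §2]). We use the following published result, in which $\psi$ need not be cyclic or separating.

**Theorem (Ceyhan–Faulkner [CF, Lemmas 2 and 3]).** *Let $X\ge0$ generate a half-sided modular translation, that is, $X\Omega=0$ and $e^{itX}Me^{-itX}\subset M$ for $t\ge0$. If $\langle X\rangle_\psi<\infty$, there is $R\in[0,\langle X\rangle_\psi]$ such that*
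$$\langle X\rangle_{u'_s\psi}=R+e^{-2\pi s}\big(\langle X\rangle_\psi-R\big)\quad(s\in\mathbb R),\qquad\langle X\rangle_{\hat\psi}\le2R .$$

If the inclusion holds for $t\le0$ instead, the same is true with $e^{2\pi s}$ in place of $e^{-2\pi s}$. This follows by passing to the conjugate Hilbert space.

For a double cone $O$, let $B_O$ be the conformal transform of $B$, so that $\mathcal A(O)$ has modular operator $e^{-2\pi B_O}$. The next lemma is a form of the sum rule [CF, Lemma 1].

**Lemma 3.2.** *If $\psi\in\mathcal H^{1/2}$ and $O\subset\tilde O$, then*
$$S_O(\psi)\le S_{\tilde O}(\psi)\le S_O(\psi)+2\pi\langle B_{\tilde O}-B_O\rangle_\psi .$$

*Proof.* The function $\langle\psi,u_s\psi\rangle$ is the characteristic function of the logarithm of the relative modular operator. This variable has integrable positive part and mean $-S_{O_1}(\psi)$. By Lemma 3.1(ii), the entropy is finite exactly when $u_s$ has a slope, and the slope is then $-S_{O_1}(\psi)$. The same holds for $u_s'$ and the relative entropy $S'_{O_1}$ on the commutant.

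By (3.1), (2.1) and Lemma 3.1(i), we get $S_O=S'_O+2\pi\langle B_O\rangle_\psi$ for $O=O_1$, and by covariance for all $O$. Finally, $S_O$ increases with $O$ and $S'_O$ decreases. ∎

Thus finiteness of $S_O(\psi)$ does not depend on $O$. When the entropy is finite, $\ell\mapsto S_{O_\ell}(\psi)$ is locally Lipschitz.

**Proposition 3.3.** *Let $\psi\in\mathcal D$. Then $u_s\psi$ and $\hat\psi$ lie in $\mathcal H^{1/2}$. There is a linear functional $r$ on $\mathfrak g_+\oplus\mathfrak g_-$, nonnegative on $\mathcal C_\pm$, such that for all $X\in\mathfrak g$*
$$\langle X\rangle_\psi-\langle X\rangle_{u_s\psi}=(1-e^{-2\pi s})\,r(X_+)+(1-e^{2\pi s})\,r(X_-).\tag{3.2}$$
*With $m=r(P_+)+r(P_-)$ we have*
$$|r(X_+)|+|r(X_-)|\le Cm\|X\|,\qquad\langle H\rangle_{\hat\psi}\le m.\tag{3.3}$$
*If the entropy is finite, the upper left derivative of $S_{O_\ell}(\psi)$ at $\ell=1$ is at most $2\pi m$.*

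*Proof.* For $X\in\mathcal C_\pm$ let $r(X)$ be the number $R$ of the Ceyhan–Faulkner theorem. By (3.1) and (2.2), formula (3.2) holds for such $X$. Taking $X=P_\pm$ shows that $u_s\psi,\hat\psi\in\mathcal H^{1/2}$ and $\langle H\rangle_{\hat\psi}\le m$.

The left side of (3.2) is linear in $X$, so $r$ extends linearly from the open sets $\mathcal C_\pm$. It is nonnegative near $P_\pm$, which gives the first bound in (3.3).

For the derivative, apply Lemma 3.2 to $\hat\psi$, which has the same entropies as $\psi$ for $\ell\le1$. The generator $B_{O_\ell}=\frac12(\ell P-K/\ell)$ has derivative $H$ at $\ell=1$. So the upper left derivative is at most $2\pi\langle H\rangle_{\hat\psi}\le2\pi m$.

It remains to show that the left side of (3.2) vanishes for $X\in\mathfrak g_0$. Put $\psi_t=e^{itX}\psi$, with state $\varphi_t$ on $M$. Since $e^{itX}$ normalizes $M$ and fixes $\Omega$,
$$w_t:=u_s^*e^{itX}u_se^{-itX}=\varphi^{is}\varphi_t^{-is}.$$
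By Lemma 3.1(i), $w_t$ has slope $\langle X\rangle_{u_s\psi}-\langle X\rangle_\psi$. We show that $\varphi(w_t^*)=1+O(t^2)$, so that this slope is zero.

Let $e$ be the support of $\varphi$. Let $\mu$ be the spectral measure, in the vector $\varphi^{1/2}$, of the relative modular operator defined by $\Delta_{\varphi_t,\varphi}^{1/2}\,y\varphi^{1/2}=\varphi_t^{1/2}ye$. Then $\varphi(w_t^*)=\int\lambda^{is}d\mu$, with $0^{is}=0$, and $\int\lambda\,d\mu\le1$. The variational formula for the resolvent gives
$$\int\frac{\lambda}{1+\lambda}\,d\mu=\inf_{y\in M}\big(\|(1-y)\psi\|^2+\|ey^*\psi_t\|^2\big)\ge\tfrac12|\langle\psi_t,\psi\rangle|^2=\tfrac12-O(t^2).$$
The inequality holds because $\langle\psi_t,\psi\rangle=\langle\psi_t,(1-y)\psi\rangle+\langle ey^*\psi_t,\psi\rangle$. Hence
$$\int\frac{(\lambda-1)^2}{\lambda+1}\,d\mu+\Big(1-\int\lambda\,d\mu\Big)=2-4\int\frac{\lambda}{1+\lambda}\,d\mu=O(t^2).$$
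Both terms on the left are nonnegative, so each is $O(t^2)$. Since
$$|\lambda^{is}-1-is(\lambda-1)|\le C_s\frac{(\lambda-1)^2}{\lambda+1}\qquad(\lambda\ge0),$$
the claim follows. ∎

## 4. Proof of Theorem B

**Lemma 4.1.** *Let $\psi\in\mathcal D$ be a unit vector and let $X\in\mathfrak g$ be positive. Let $z_1,\dots,z_n$ be contractions localized in double cones with mutually spacelike closures, such that each $z_i\psi$ is a unit vector in $\mathcal H^{1/2}$. Then*
$$\sum_i\big(\langle X\rangle_\psi-\langle X\rangle_{z_i\psi}\big)\le\langle X\rangle_\psi .$$

*Proof.* Put $z=z_1\cdots z_n$. For small $t$, locality gives
$$z^*e^{itX}z=\Big(\prod_iz_i^*e^{itX}z_ie^{-itX}\Big)e^{itX}.$$
By Lemma 3.1(i), this family has slope $\langle X\rangle_\psi+\sum_i(\langle X\rangle_{z_i\psi}-\langle X\rangle_\psi)$. Its expectation in $\psi$ is the characteristic function of $X\ge0$ in the unit vector $z\psi$. By Lemma 3.1(ii) the slope is nonnegative. ∎

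Now let $d\ge3$. By (2.3) and lower semicontinuity of relative entropy, it suffices to prove Theorem B for unit vectors $\psi=z\Omega$ with $z\in\mathcal A(O_3)'$ smooth. On $\mathcal A(O_3)$ the state of $\psi$ is at most $\|z\|^2\omega$, so all entropies are finite.

For $|\mathbf x|\le1$ and $0<\ell\le2$, put $O(\mathbf x,\ell)=O_\ell+(0,\mathbf x)$ and $S(\mathbf x,\ell)=S_{O(\mathbf x,\ell)}(\psi)$. By Lemma 3.2 this function is jointly continuous, and locally Lipschitz in $\ell$. Write $\partial_\ell S$ for its upper left derivative.

**Step 1: $S(\mathbf x,\ell)\to0$ as $\ell\to0$.** After a translation we may take $\mathbf x=0$ and $z\in M'$. Then $S(0,\ell)$ is the relative entropy of $\varphi_\ell=\varphi\circ\delta_\ell$ on $M$. By Lemma 2.1,
$$\varphi_\ell(y)=\langle\ell^H\Delta^{-1/4}z^*z\Omega,\,j(y)\rangle .$$
Since $\ker H=\mathbb C\Omega$, we get $\|\varphi_\ell-\omega\|\to0$.

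Let $\nu$ be the spectral measure of $\Delta_{\varphi_\ell,\omega}$ in $\Omega$, so that the entropy is $\int\lambda\log\lambda\,d\nu$. By the Powers–Størmer inequality, $\int(\sqrt\lambda-1)^2d\nu\le\|\varphi_\ell-\omega\|\to0$. Since $\varphi_\ell\le\|z\|^2\omega$, we can write $\varphi_\ell^{1/2}=y\Omega$ with $y\in M$ and $\|y\|\le\|z\|$. Then $\int\lambda^2d\nu=\|\varphi_\ell^{1/2}y\|^2\le\|z\|^2$. The entropy tends to zero by uniform integrability.

**Step 2: extracting energy from one cone.** Let $g$ be the dilation by $\ell$ followed by the translation by $(0,\mathbf x)$. Apply Proposition 3.3 to $U(g)^*\psi$ and transport back. We obtain partial isometries $u_s\in\mathcal A(O(\mathbf x,\ell))$, a number $m=m(\mathbf x,\ell)\ge0$, and linear functionals $r_\pm(X)=r((\operatorname{Ad}g^{-1}X)_\pm)$. Since $\|\operatorname{Ad}g^{-1}\|\le C/\ell$, they satisfy
$$\ell\,\partial_\ell S\le2\pi m,\qquad|r_+(X)|+|r_-(X)|\le Cm\|X\|/\ell .\tag{4.1}$$

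The dilation generator $D_{\mathbf x}=\operatorname{Ad}g\,D$ about $(0,\mathbf x)$ has norm at most $C$, independently of $\ell$. Because $D=\frac12(P_+-P_-)$, we have $(r_+-r_-)(D_{\mathbf x})=m/2$.

Fix a basis $X_1,\dots,X_N$ of $\mathfrak g$ consisting of positive generators. Expanding $D_{\mathbf x}$ in it, we find an index $i=i(\mathbf x,\ell)$ with $|(r_+-r_-)(X_i)|\ge cm$. For $\sigma=2\pi s\in[-1,1]$, formulas (3.2) and (4.1) give
$$\langle X_i\rangle_\psi-\langle X_i\rangle_{u_s\psi}\ge\sigma\,(r_+-r_-)(X_i)-C\sigma^2m/\ell .$$
Choose $\sigma=\pm\varepsilon\ell$, with the favourable sign and a small constant $\varepsilon$. The right side is then at least $c\,\ell\,m$.

**Step 3: summing.** Take points $\mathbf x_n$ in the unit ball at mutual distance at least $3\ell$. Group them by the index $i(\mathbf x_n,\ell)$ and apply Lemma 4.1 to each group. By (4.1) and (R1),
$$\sum_n\ell^2\,\partial_\ell S(\mathbf x_n,\ell)\le2\pi\sum_n\ell\,m(\mathbf x_n,\ell)\le C\sum_i\langle X_i\rangle_\psi\le C\langle H\rangle_\psi .$$
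Averaging over the translates of the lattice $3\ell\,\mathbb Z^{d-1}$ gives
$$\int_{|\mathbf x|\le1}\partial_\ell S(\mathbf x,\ell)\,d\mathbf x\le C\,\ell^{\,d-3}\langle H\rangle_\psi .$$
Since $d\ge3$, the right side is integrable over $0<\ell\le2$. By Step 1,
$$\int_{|\mathbf x|\le1}S(\mathbf x,2)\,d\mathbf x\le C\langle H\rangle_\psi .$$
Every $O(\mathbf x,2)$ contains $O_1$, so Theorem B follows by monotonicity. ∎

## 5. A quantitative Reeh–Schlieder theorem

From now on $\mathcal A$ satisfies the hypotheses of Theorem A. Put
$$F_\ell(\psi)=\sup\{|\langle\psi,z\Omega\rangle|:\ z\in\mathcal A(O_\ell)',\ \|z\|\le1\}.$$
This function is norm continuous and strictly positive on unit vectors. It depends only on the state of $\psi$ on $\mathcal A(O_\ell)$.

For $d=2$ we use diffeomorphism covariance in its standard infinitesimal form (see [Ca, Appendix]). That is, $\mathcal D$ carries two commuting unitary Virasoro representations whose Möbius subalgebras generate $U$. For a smooth vector field $f(x)\partial_x$ on the compactified light ray, let $T(f)$ be the sum of the left and right stress-energy tensors smeared with $f$. Then:

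* $T(f)$ is essentially self-adjoint on $\mathcal D$ and form-bounded by $1+H$;
* $e^{itT(f)}$ commutes with $\mathcal A(O_\ell)$ if $f$ vanishes near $[-\ell,\ell]$;
* $P=T(1)$ and $P_\pm=T(\frac12(1\pm x)^2)$.

We also use the quantum energy inequality of Fewster and Hollands [FeH]. With $c_L,c_R$ the central charges, it states that
$$T(h^2)\ge-\frac{c_L+c_R}{12\pi}\int h'(x)^2dx\qquad(h\in C_c^\infty(\mathbb R,\mathbb R)).\tag{5.1}$$

**Lemma 5.1.** *There are $c_0,C>0$ such that for every unit $\psi\in\mathcal H_E$ there is a unit vector $\chi$ with $|\langle\psi,\chi\rangle|\ge2c_0$ and $S_{O_1}(\chi)\le C(1+E)$.*

*Proof.* For $d\ge3$ take $\chi=\psi$ and use Theorem B. Now let $d=2$.

*A bound at each scale.* For any unit $\psi\in\mathcal D$, transport Proposition 3.3 to $O_\ell$ by a dilation, and call the resulting number $m_\psi(\ell)$. We claim that
$$m_\psi(\ell)\le C_1\big(1+\ell\langle P\rangle_\psi\big).\tag{5.2}$$

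Fix a real $\beta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-2,2]$. Put $h(x)=\beta(x)(1\pm x)/\sqrt2$ and $f(x)=\ell\,h(x/\ell)^2$. By (5.1), $T(f)\ge-C$ uniformly in $\ell$.

Next choose $A>\max h^2$, apply (5.1) to $\sqrt\ell\,(A-h(x/\ell)^2)^{1/2}\beta(x/n)$, and let $n\to\infty$. The energy density of $\psi$ is smooth on the circle, so dominated convergence gives $\langle T(f)\rangle_\psi\le A\ell\langle P\rangle_\psi+C$.

The dilated generator $P_\pm^\ell=T((\ell\pm x)^2/2\ell)$ differs from $T(f)$ by an operator that commutes with $u_s\in\mathcal A(O_\ell)$. Therefore
$$\langle P^\ell_\pm\rangle_\psi-\langle P^\ell_\pm\rangle_{u_s\psi}=\langle T(f)\rangle_\psi-\langle T(f)\rangle_{u_s\psi}\le C\big(1+\ell\langle P\rangle_\psi\big).$$
Letting $s\to\pm\infty$ in (3.2) proves (5.2).

*Overlap at a small scale.* Let $\psi\in\mathcal H_E$ and $\ell=1/(1+E)$. Since $P\le2H$, we have $m_\psi(\ell)\le3C_1$. By (3.3), the state of $\psi$ on $\mathcal A(O_\ell)$, dilated to $M$, is represented by a unit vector with $\langle H\rangle\le3C_1$.

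Such vectors form a norm compact set, because $H$ has discrete spectrum. So $F_1\ge4c_0$ on this set, for some $c_0>0$. Hence there is a contraction $z\in\mathcal A(O_\ell)'$ with $|\langle\psi,z\Omega\rangle|\ge3c_0$.

*Smoothing.* Average $\alpha_g(z)$ against a smooth probability density on $G$ that is supported in $\{\exp X:\|X\|\le\varepsilon\ell\}$ and whose first derivatives have $L^1$ norm at most $C/(\varepsilon\ell)$. Call the result $\tilde z$.

For a small constant $\varepsilon$ independent of $E$, all $g$ in the support satisfy $g^{-1}O_{\ell/2}\subset O_\ell$ and, by (R2), $\|U(g)^*\psi-\psi\|\le c_0$. Thus
$$\tilde z\in\mathcal A(O_{\ell/2})',\qquad|\langle\psi,\tilde z\Omega\rangle|\ge2c_0,\qquad\|P\tilde z\Omega\|\le C/\ell .$$

Put $\chi=\tilde z\Omega/\|\tilde z\Omega\|\in\mathcal D$. Its state on $\mathcal A(O_{\ell/2})$ is at most $(2c_0)^{-2}\omega$, so $S_{O_{\ell/2}}(\chi)\le C$. By Proposition 3.3 and (5.2),
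$$S_{O_1}(\chi)\le C+2\pi C_1\int_{\ell/2}^1\big(1+\lambda\langle P\rangle_\chi\big)\frac{d\lambda}\lambda\le C(1+E).\qquad∎$$

**Proposition 5.2.** *There is $\kappa\ge1$ with the following property. For all $E\ge1$ and $\eta\in\mathcal H$ there is $y\in M$ such that*
$$\Pi_Ej(y)=\Pi_E\eta,\qquad\|y\|\le e^{\kappa E}\|\eta\|.$$

*Proof.* Let $\psi\in\mathcal H_E$ be a unit vector with state $\varphi$ on $M$, and put $F=F_1(\psi)$. We first show that $F\ge e^{-CE}$.

Let $e\in M$ be the support of the positive part of $\varphi-\omega$. By the Powers–Størmer inequality,
$$\varphi(1-e)+\omega(e)=1-\tfrac12\|\varphi-\omega\|\le\langle\varphi^{1/2},\Omega\rangle\le F .$$
We may assume $F\le c_0^2$. The vector $\chi$ of Lemma 5.1 then satisfies $\|e\chi\|\ge|\langle e\psi,\chi\rangle|\ge c_0$. Restricting the relative entropy to the algebra generated by $e$ gives
$$C(1+E)\ge S_{O_1}(\chi)\ge c_0^2\log(1/F)-\log2 .$$
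So $F\ge e^{-CE}$.

Next put $N(\psi)=\sup\{|\langle\psi,j(y)\rangle|:y\in M,\ \|y\|\le1\}$. By (R2), $\|B^n\psi\|\le C^n(E+1)\cdots(E+n)$. Summing the exponential series gives $\|\Delta^\varepsilon\psi\|\le2^{E+1}$ for a fixed $\varepsilon\in(0,\frac14]$.

For $\|y\|\le1$ consider the function $\langle\Delta^\varepsilon\psi,\Delta^{\zeta-\varepsilon}y\Omega\rangle$ on the strip $\frac14\le\operatorname{Re}\zeta\le\frac12+\varepsilon$. It is bounded by $2^{E+1}$ throughout, and by $N(\psi)$ on the left edge. At $\zeta=\frac12$ the supremum of its modulus over $y$ is $F$, since $\Delta^{1/2}y\Omega=Jy^*J\Omega$. The three lines theorem gives
$$F\le2^{E+1}N(\psi)^\theta,\qquad\theta=\frac{\varepsilon}{\varepsilon+1/4}.$$
Hence $N(\psi)\ge e^{-\kappa E}$ for a constant $\kappa$.

The set $\{\Pi_Ej(y):\|y\|\le1\}$ is convex, balanced and weakly compact. By the Hahn–Banach theorem it contains the ball of radius $e^{-\kappa E}$ in $\mathcal H_E$. ∎

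## 6. Fields at a point

From now on $L$ ranges over $2,4,8,\dots$.

**Proposition 6.1.** *There is $a>0$ such that for every $v\in\mathcal H_E$ and every $L$ there is $y_L\in M$ with*
$$\|y_L\|\le L^{a(1+E)}\|v\|,\qquad\|v-j(y_L)\|\le L^{a(1+E)}e^{-L}\|v\|.$$

*Proof.* Put $\tau=2\kappa+1$ and let $\|\eta_0\|\le e^{-\kappa}$. Starting from $z_0=0$, we construct $z_n\in M$ and vectors $\eta_n$ with
$$e^{-n\tau H}\eta_0=j(z_n)+\eta_n,\qquad\|z_n\|\le n,\qquad\|\eta_n\|\le e^{-\kappa2^n}.$$

Given $z_n$ and $\eta_n$, Proposition 5.2 provides a contraction $y\in M$ with $\Pi_{2^n}(\eta_n-j(y))=0$. Put
$$z_{n+1}=\delta_{e^{-\tau}}(z_n+y),\qquad\eta_{n+1}=e^{-\tau H}(\eta_n-j(y)).$$
Lemma 2.1 gives the required identity. Moreover $\|\eta_{n+1}\|\le2e^{-\tau2^n}\le e^{-\kappa2^{n+1}}$.

For a unit vector $v\in\mathcal H_E$ and $L=2^n$, apply this to $\eta_0=e^{-\kappa-n\tau E}e^{n\tau H}v$, and put $y_L=e^{\kappa+n\tau E}z_n$. It remains to choose $a$ so that $ne^{\kappa+n\tau E}\le2^{na(1+E)}$ for all $n\ge1$ and $E\ge0$. ∎

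For a form $T$ on $\mathcal D$, let $|T|_k$ be its norm as an operator $\mathcal H^k\to\mathcal H^{-k}$.

**Lemma 6.2.** *For $w\in M$, $\Lambda\ge0$ and all $L$,*
$$\|\Pi_\Lambda w\Pi_\Lambda\|\le L^{2a(1+\Lambda)}\big(\|j(w)\|+2e^{-L}\|w\|\big).\tag{6.1}$$
*If $\|w\|\le L^b$ and $\|j(w)\|\le L^be^{-L}$, then $|w|_k\le C_b/L$ for all $k\ge2b+2$.*

*Proof.* For $y,z\in M$, cyclicity of the trace and Hölder's inequality give
$$|\langle j(y),w\,j(z)\rangle|=|\operatorname{tr}\big(j(w)\,z\,\omega^{1/2}y^*\big)|\le\|j(w)\|\,\|y\|\,\|z\|.$$
Approximating two unit vectors of $\mathcal H_\Lambda$ by $j(y)$ and $j(z)$, as in Proposition 6.1, proves (6.1).

For the second claim take $\Lambda=\sqrt L$. Then
$$|w|_k\le\|\Pi_\Lambda w\Pi_\Lambda\|+2\Lambda^{-k}\|w\|\le3L^{b+2a(1+\sqrt L)}e^{-L}+2L^{b-k/2}\le C_b/L .\qquad∎$$

Call a sequence $(y_L)$ in $M$ a *rapid approximation* of $v$ if $\|y_L\|$ and $e^L\|v-j(y_L)\|$ are polynomially bounded in $L$. Lemma 6.2, applied to $y_{2L}-y_L$, shows that such a sequence converges in $|\cdot|_k$ for large $k$. Applied to the difference of two rapid approximations of $v$, it shows that the limit depends only on $v$. Define
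$$\Phi_v=\Phi_v(0):=\lim_Ly_L\qquad(v\in V).$$

This is linear in $v$. By Proposition 6.1,
$$|\Phi_v|_k\le C_E\|v\|\qquad\text{for }v\in\mathcal H_E,\quad k=\lceil2a(1+E)\rceil+2.\tag{6.2}$$
Taking adjoints and dilates of a rapid approximation gives
$$\Phi_v^*=\Phi_{Jv},\qquad\delta_\rho(\Phi_v)=\Phi_{\rho^Hv}\quad(0<\rho\le1).\tag{6.3}$$

Say that a form is *localized in $O$* if it is a $|\cdot|_k$-limit of elements of $\mathcal A(O)$ for some $k$. Since $\Phi_v=\delta_\rho(\Phi_{\rho^{-H}v})$, the form $\Phi_v$ is localized in every $O_\rho$.

Let $\mathcal E$ be the space of $\chi\in\mathcal D$ for which $s\mapsto\Delta^{is}\chi$ extends to an entire function with values in every $\mathcal H^k$. It is $\mathfrak g$-invariant by (2.2). Gaussian smoothing in $s$ shows that it meets every closed $U$-invariant subspace in a dense set. By construction,
$$\langle\chi,\Phi_v\Omega\rangle=\langle\Delta^{-1/4}\chi,v\rangle\qquad(\chi\in\mathcal E).\tag{6.4}$$
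Since $\Delta^{-1/4}\mathcal E=\mathcal E$, the map $v\mapsto\Phi_v$ is injective.

**Lemma 6.3.** *A form $T$ localized in $O_1$ with $T\Omega=0$ vanishes.*

*Proof.* Let $T=\lim T_n$ with $T_n\in M$. For smooth $z_1,z_2\in M'$,
$$\langle z_1\Omega,Tz_2\Omega\rangle=\lim\langle z_2^*z_1\Omega,T_n\Omega\rangle=\langle z_2^*z_1\Omega,T\Omega\rangle=0 .$$
Now use (2.3). ∎

**Proposition 6.4.** *For $X\in\mathfrak g$ put $X^c=X_0-iX_++iX_-$. Then $[X,\Phi_v]=\Phi_{X^cv}$.*

*Proof.* By (R2), $i[X,\Phi_v]$ is the $|\cdot|_{k+2}$-limit of $t^{-1}(\alpha_{\exp tX}\Phi_v-\Phi_v)$. Since $\Phi_v$ is localized in $O_{1/2}$, the commutator is localized in $O_1$.

For $\chi\in\mathcal E$, analytic continuation of (2.2) gives $\Delta^{-1/4}X\chi=(X_0+iX_+-iX_-)\Delta^{-1/4}\chi$. By (6.4),
$$\langle\chi,[X,\Phi_v]\Omega\rangle=\langle\Delta^{-1/4}X\chi,v\rangle=\langle\Delta^{-1/4}\chi,X^cv\rangle=\langle\chi,\Phi_{X^cv}\Omega\rangle .$$
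By Gaussian smoothing, $\mathcal E$ is dense in every $\mathcal H^k$. So Lemma 6.3 applies to the difference of the two forms. ∎

## 7. Proof of Theorem A

Let $\Phi_v(x)$ be the translate of $\Phi_v$ by $x\in\mathbb R^d$.

**Covariance.** The map $X\mapsto X^c$ extends to an automorphism of $\mathfrak g_{\mathbb C}$, and $D^c=-iH$. It therefore sends translations, Lorentz generators and special conformal generators to operators that respectively raise, preserve and lower $H$.

Let $Q$ be the connected stabilizer of the origin, with Lie algebra $\mathfrak q$. For $X\in\mathfrak q$, the operator $X^c$ preserves $\mathcal H_E$ and is bounded there. By (6.2) and Proposition 6.4, the form $\alpha_{\exp(-tX)}(\Phi_{\exp(itX^c)v})$ has zero derivative in $t$. Hence
$$\alpha_q(\Phi_v)=\Phi_{\pi(q)v}\qquad(q\in Q),$$
where $\pi$ is a norm-smooth representation of $Q$ on each $\mathcal H_E$ with $\pi(\exp X)=e^{iX^c}$.

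Write $\tau_x$ for translation by $x$. Along any path from the identity to $g$ that keeps $x$ in $\mathbb R^d$, we obtain
$$\alpha_g(\Phi_v(x))=\Phi_{\pi(\tau_{gx}^{-1}g\tau_x)v}(gx).\tag{7.1}$$
If $Hv=hv$ and $v$ is annihilated by the lowering operators, this is the transformation law of a primary field of dimension $h$.

For $d\ge3$ the Lorentz algebra is the derived algebra of the centralizer of $D$. Its complexification is therefore mapped onto $\mathfrak{so}(d)_{\mathbb C}$, the derived algebra of the centralizer of $H$. This algebra acts boundedly on $\mathcal H_E$, so only finitely many irreducible types of $\mathrm{Spin}(d)$ occur there. Hence each $v$ generates a finite-dimensional Lorentz multiplet. For $d=2$ this holds because $\dim\mathcal H_E<\infty$.

**Energy bounds and domain.** For $F\in\mathcal S(\mathbb R^d,\mathcal H_E)$ put
$$\Phi(F)=\int\Phi_{F(x)}(x)\,dx,\qquad\Phi_v(f)=\Phi(fv).$$
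Let $k$ be as in (6.2). By (R2), $|\Phi(F)|_k$ is bounded by a Schwartz seminorm of $F$.

The element $\operatorname{Ad}(\tau_x^{-1})H$ is the sum of a translation generator and an element of $\mathfrak q$, both polynomial in $x$. Proposition 6.4 and an integration by parts give $[H,\Phi(F)]=\Phi(\mathsf LF)$. Here $\mathsf L$ is a first order differential operator whose coefficients are polynomials with values in $B(\mathcal H_E)$.

So all iterated commutators with $H$ have finite $|\cdot|_k$ norm, with the same $k$. From
$$(1+H)^n\Phi(F)=\sum_{i=0}^n\binom ni\Phi(\mathsf L^iF)(1+H)^{n-i}$$
we obtain
$$\|(1+H)^{n-k}\Phi(F)\xi\|\le p_{E,n}(F)\,\|(1+H)^{n+k}\xi\|\tag{7.2}$$
with Schwartz seminorms $p_{E,n}$. Thus $\Phi(F)$ preserves $\mathcal D$, and all correlation functions are tempered. The case $n=k$ is assertion 2. By (6.3), $\Phi(F)^*\supset\Phi(JF)$.

**Affiliation and locality.** Let $F\in C_c^\infty(O,\mathcal H_E)$ and $T=\Phi(F)$. Riemann sums converge in $|\cdot|_{k+1}$, so $T$ is localized in a double cone $O_0$ with $\overline{O_0}\subset O$. Hence $T$ commutes on $\mathcal D$ with every smooth element of $\mathcal A(O_0)'$.

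By smearing, every $z\in\mathcal A(O)'$ is a strong limit of such elements. Therefore $z\overline T\subset\overline Tz$, that is, $\overline T$ is affiliated with $\mathcal A(O)$.

The truncations $T_n=\overline T\,1_{[0,n]}(|\overline T|)$ lie in $\mathcal A(O)$, and $T_n\to T$ and $T_n^*\to T^*$ pointwise on $\mathcal D$. It follows that fields smeared in spacelike separated double cones commute on $\mathcal D$. A partition of unity and (7.2) extend this to arbitrary spacelike separated supports.

**Cyclicity.** Let $\mathcal K$ be the closed span of the vectors $\Phi_v(f)\Omega$ with $v\in V$ and $f\in C_c^\infty(O)$. By (7.2) it contains $\Phi(F)\Omega$ for all $F\in C_c^\infty(O,\mathcal H_E)$.

If $\chi\perp\mathcal K$, then $\langle\chi,U(\tau_x)\Phi_v(f)\Omega\rangle$ vanishes for small $x$, and hence for all $x$ by the spectrum condition. So $\mathcal K$ does not depend on $O$. By (7.1) it is $U$-invariant.

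For $\chi\in\mathcal E\cap\mathcal K^\perp$ the continuous function $\langle\chi,\Phi_v(x)\Omega\rangle$ vanishes identically, and (6.4) gives $\chi=0$. Hence $\mathcal K=\mathcal H$. This completes assertion 1.

**Generation.** By covariance it suffices to treat $O_1$. Let $\mathcal N\subset M$ be the von Neumann algebra generated by the closures of the $\Phi_v(f)$ with $f\in C_c^\infty(O_1)$. The truncations above show that $\Omega$ is cyclic for $\mathcal N$, and that each $\Phi_v(f)\Omega$ lies in the domain of the Tomita operator of $\mathcal N$. By (7.2) and closedness, this domain contains
$$\mathcal W=\{\Phi(F)\Omega:\ F\in C_c^\infty(O_1,\mathcal H_E),\ E\ge0\}.$$

The space $\mathcal W$ is dense, lies in $\operatorname{Dom}\Delta^{1/2}$, and is $\Delta^{is}$-invariant by (N4) and (7.1). It is therefore a core for $\Delta^{1/2}$. So $\mathcal N$ and $M$ have the same Tomita operator, and
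$$\mathcal N'=J\mathcal NJ\subset JMJ=M'.$$
Thus $\mathcal N=M$, which is assertion 3.

This argument needs only a set of vectors $v$ whose span meets every $\mathcal H_E$ in a dense subspace. If $H$ has pure point spectrum, the lowest weight eigenvectors and their images under products of raising operators form such a set. By Proposition 6.4, the corresponding fields are primary fields and their derivatives. This completes assertion 4.

**Completeness.** Let $\|y\|\le1$ and $v=\rho^H\Pi_Ej(y)$. By Lemma 2.1, $\|j(\delta_\rho y)-v\|\le\rho^E$. Let $(y_L)$ be the approximation of $v$ from Proposition 6.1, and let $L$ be minimal with $e^{-L}\le\rho^E$.

Apply (6.1) to $\delta_\rho y-y_L$ with parameter $L$, and to each $y_{2L'}-y_{L'}$, $L'\ge L$, with parameter $L'$. Summing gives
$$\|\Pi_\Lambda(\delta_\rho y-\Phi_v)\Pi_\Lambda\|\le C_{E,\Lambda}\,L^{a(1+E)+2a(1+\Lambda)}\rho^E .$$
Since $L=O(|\log\rho|)$, assertion 5 follows. ∎

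The constant in (6.2) does not depend on the net when $d\ge3$. This bounds the three-point coefficients of all such theories at once.

**Corollary.** *For $d\ge3$ and $E\ge0$ there is a constant $C(d,E)$ such that $|\langle\xi,\Phi_v(0)\eta\rangle|\le C(d,E)$ for all unit vectors $\xi,v,\eta\in\mathcal H_E$, in every conformal net on $\mathbb R^d$.*
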